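\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\SND}{\mathcal{S}_{n,d}}
\newcommand{\MND}{M_{n,d}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\PROB}[1]{\mathbb{P}\left\{#1\right\}}
\newcommand{\EXP}[1]{\mathbb{E}\left\{#1\right\}}

\begin{document}

\title{The moment curve is the worst case\\ for random hyperplane search trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A random hyperplane search tree partitions $n$ points of $\RR^d$ recursively, each time by the hyperplane through $d$ randomly chosen points. Devroye and King showed that, in the worst case, its height is $(1+\Theta(1/\sqrt d))\log_2 n$ and its mean depth is $(1+\Theta(1/d))\log_2 n$. We determine both constants exactly in every dimension: they are attained on the moment curve. Moreover, for every $n$ and $d$, the moment curve maximizes the depth of a random point in the stochastic order.

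The main step is to show that the moment curve has the least balanced random split in the convex order. This is a summed form of the generalized upper bound conjecture of Eckhoff, Linhart and Welzl. The same method proves the conjectured bound on the number of vertices of level at most $k$ for arrangements of halfspaces in $\RR^d$, which was known within a factor of $2$. For $({\le}k)$-facets of point sets it reduces the known factor from $4$ to $2$, and to $1$ when $k<n/(d+1)-d$.
\end{abstract}

\section{Introduction}

The cost of searching a partition tree depends on how evenly its nodes divide the data. In a randomized $k$-d tree the law of a split is the same for every data set. If instead we cut along a hyperplane spanned by data points, the law depends on the geometry of the input, and it makes sense to ask which input is worst. The natural candidate is the moment curve point set
$$
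\MND=\{(i,i^2,\dots,i^d):1\le i\le n\},
$$
whose convex hull has the largest possible number of facets by McMullen's Upper Bound Theorem \cite{mcmullen}. This paper confirms that it is the worst input.

\subsection{Random hyperplane search trees}

Let $\SND$ be the family of $n$-point subsets of $\RR^d$ in general position. The \emph{random hyperplane search tree} on $S\in\SND$ is a single leaf holding $S$ if $n<d$. Otherwise the root holds $d$ points drawn uniformly without replacement, and two independent subtrees are built on the points on either side of the hyperplane they span. The root has depth $0$. We write $H(S)$ for the largest depth of a data point, $D(S)$ for the mean depth of the data points, and $\Delta(S)$ for the depth of a uniformly random data point. The worst-case height constant is
$$
C_H(d)=\inf\Big\{c:\ \lim_{n\to\infty}\ \sup_{S\in\SND}\PROB{H(S)>c\log_2 n}=0\Big\},
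$$
and $C_D(d)$ is defined in the same way from $D(S)$. Logarithms without a base are natural.

These trees were analyzed by Devroye, King and McDiarmid \cite{dkm}. Devroye and King \cite{dk} proved that $C_H(d)=1+\Theta(d^{-1/2})$ and $C_D(d)=1+\Theta(d^{-1})$. Exact values were available for $d\le3$, where the geometric conjecture below is a theorem.

\paragraph{Splits and $k$-facets}
Give the root hyperplane a random orientation, and let $N(S)$ be the number of points strictly on its negative side. An oriented hyperplane spanned by points of $S$, with $k$ points on its negative side, is a \emph{$k$-facet}. The number of $j$-facets with $j\le k$ is
$$
e_{\le k}(S)=2\binom nd\PROB{N(S)\le k}.
$$
The generalized upper bound conjecture of Eckhoff \cite{eckhoff}, Linhart \cite{linhart} and Welzl \cite{welzl}, in the form stated in \cite[Conjecture~1]{dk}, is that
\begin{equation}\label{eq:conj}
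e_{\le k}(S)\le e_{\le k}(\MND)\qquad\text{for all }k<(n-d)/2.
\end{equation}
It holds for $d=2$ (Peck \cite{peck}, Alon and Gy\H{o}ri \cite{alon}), for $d=3$ (Welzl \cite{welzl}), and for $n=d+4$ (Streltsova and Wagner \cite{sw1}). In general Wagner \cite{wagner} proved it within a factor of $4$; see \cite{sw1,hns} for recent accounts. The conjecture also has an affine form, in which one counts the vertices of a simple arrangement of $n$ halfspaces in $\RR^d$ that have \emph{level} at most $k$, that is, lie outside at most $k$ of the closed halfspaces. Linhart \cite{linhart} proved the affine form for $d\le4$, and Wagner \cite{wagner} proved it within a factor of $2$ for all $d$.

\subsection{Results}

Throughout, $t=\lceil d/2\rceil$ and
$$
\varphi(\lambda)=2\prod_{i=t}^{2t-1}\frac{i}{i+\lambda},\qquad
\mu=\sum_{i=t+1}^{2t}\frac1i,\qquad
\gamma=\inf_{\lambda>1}\frac{\lambda}{\log(1/\varphi(\lambda))}.
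$$

\begin{theorem}\label{thm:constants}
For every $d\ge1$,
$$
C_H(d)=\gamma\log 2\qquad\text{and}\qquad C_D(d)=\frac{\log2}{\mu}.
$$
These are the limits in probability of $H(\MND)/\log_2n$ and $D(\MND)/\log_2n$. As $d\to\infty$,
$$
C_H(d)=1+\sqrt{\frac{2}{d\log2}}+\mathcal O\Big(\frac1d\Big),\qquad
C_D(d)=1+\frac{1}{2d\log2}+\mathcal O\Big(\frac1{d^2}\Big).
$$
\end{theorem}

Thus $(C_H,C_D)$ is approximately $(2.988,1.386)$ for $d=1,2$, $(2.213,1.188)$ for $d=3,4$, and $(1.927,1.124)$ for $d=5,6$.\footnote{The numerical values quoted for $d\le2$ in \cite{dk} differ from these by a factor of $(\log2)^2$, owing to the conversion to base $2$.} For the depth, the comparison with the moment curve holds at every finite $n$.

\begin{theorem}\label{thm:depth}
For all $n,d\ge1$, all $S\in\SND$ and all $h$,
$$
\PROB{\Delta(S)\ge h}\le\PROB{\Delta(\MND)\ge h}.
$$
In particular, $\MND$ maximizes $\EXP{D(S)}$.
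\end{theorem}

Both theorems rest on the following inequality for a single split.

\begin{theorem}\label{thm:convex}
For all $n\ge d\ge1$, all $S\in\SND$ and every convex function $\psi$,
$$
\EXP{\psi(N(S))}\le\EXP{\psi(N(\MND))}.
$$
Equivalently, $\sum_{l\le k}e_{\le l}(S)\le\sum_{l\le k}e_{\le l}(\MND)$ for every $k$.
\end{theorem}

For $\psi(m)=\binom mj$ this is the Upper Bound Theorem applied to a random sample of $d+j$ points, in the manner of Clarkson and Shor \cite{cs}. The height, however, is governed by a moment whose order need not be an integer. Our method also settles the affine conjecture for vertices.

\begin{theorem}\label{thm:affine}
Let $d\ge1$ and $0\le k\le n-d-1$.
\begin{enumerate}
\item A simple arrangement of $n$ halfspaces in $\RR^d$ has at most $e_{\le k}(\MND)$ vertices of level at most $k$.
\item Every $S\in\SND$ satisfies $e_{\le k}(S)\le\min\big(2,\frac{n}{n-d-k}\big)\,e_{\le k}(\MND)$.
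\item If $(d+1)(k+d)<n$, then every $S\in\SND$ satisfies $e_{\le k}(S)\le e_{\le k}(\MND)$.
\end{enumerate}
\end{theorem}

We do not prove \eqref{eq:conj} in the remaining range of $k$. Theorems \ref{thm:constants} and \ref{thm:depth} do not need it.

\subsection{Outline}

Section \ref{sec:moment} treats the moment curve and supplies the lower bounds. Section \ref{sec:hemi} contains the main new ingredient, a two-sided bound on certain alternating sums over the cells of an arrangement in a hemisphere. In Section \ref{sec:balance} we deduce Theorem \ref{thm:convex} from it, and in Section \ref{sec:trees} we pass from splits to trees. Section \ref{sec:facets} proves Theorem \ref{thm:affine}.

\section{Moment curve point sets}\label{sec:moment}

A random choice of $d$ points of $\MND$ divides the others into $d+1$ gaps, whose sizes form a uniformly random composition of $n-d$. An affine function restricted to the moment curve is a polynomial of degree at most $d$, so the gaps lie alternately on the two sides of the hyperplane. The gap sizes are exchangeable. Hence $N(\MND)$ is distributed as the total size of the first $p$ gaps, where $p$ is $\lfloor(d+1)/2\rfloor$ or $\lceil(d+1)/2\rceil$ with equal probability. As observed in \cite{dk}, this gives
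\begin{equation}\label{eq:binomial}
N(\MND)\ \overset{\mathcal L}{=}\ \mathrm{binomial}(n-d,B),\qquad B\ \overset{\mathcal L}{=}\ \mathrm{beta}(t,t).
\end{equation}
For even $d$ one uses that the equal mixture of beta$(t+1,t)$ and beta$(t,t+1)$ is beta$(t,t)$. Note that $\varphi(\lambda)=2\,\EXP{B^\lambda}$, $\varphi(1)=1$ and $\varphi'(1)=-\mu$.

\subsection{Counting $({\le}k)$-facets}

Write $[n]=\{1,\dots,n\}$. For $0\le b\le d$ and $0\le k\le n-d-1$, put
$$
W_d(b,k)=\binom{k+d-b}{k}\binom{n-d-1-k+b}{b}.
$$

\begin{lemma}\label{lem:count}
We have
\begin{align}
e_{\le k}(\MND)&=\sum_{b=0}^dW_d\big(\min(b,d-b),k\big)&&(0\le k\le n-d-1),\label{eq:count1}\\
\sum_{l\le k}e_{\le l}(\MND)&=\sum_{0\le b\le d/2}(d+1-2b)\,W_{d+1}(b,k)&&(0\le k\le n-d-2).\label{eq:count2}
\end{align}
\end{lemma}

\begin{proof}
The number $W_d(b,k)$ counts the $d$-subsets of $[n]$ with exactly $d-b$ members before the $(k+1)$st non-member. The first $p$ gaps have total size at most $k$ if and only if at least $p$ members precede that non-member. This happens for $\sum_{b\le d-p}W_d(b,k)$ subsets, and adding the two values of $p$ gives \eqref{eq:count1}.

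The number $W_d(b,l)$ also counts the $(d+1)$-subsets of $[n]$ with exactly $l$ non-members before the $(d+1-b)$th member. Count in both ways the $(d+1)$-subsets whose $(d+1-b)$th member precedes the $(k+1)$st non-member. We obtain
$$
\sum_{l\le k}W_d(b,l)=\sum_{b'\le b}W_{d+1}(b',k).
$$
Substituting this into the sum of \eqref{eq:count1} gives \eqref{eq:count2}.
\end{proof}

\subsection{Depth and height}

Subsets of $\MND$ again lie on the moment curve. By \eqref{eq:binomial}, the occupancies of the nodes can therefore be generated as in a split tree \cite{devroye99}. Attach to each node $v$ of the infinite binary tree an independent copy $B_v$ of $B$. Given these, let each of $n$ balls independently choose an infinite path from the root, turning left at $v$ with probability $B_v$. Let $\Pi_v$ be the conditional probability that a path visits $v$. Release the balls one at a time; each stops at the first node on its path that holds fewer than $d$ balls.

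Let $Q_h(n)=n\,\PROB{\Delta(\MND)\ge h}$ be the expected number of balls at depth at least $h$, with $Q_h(0)=0$. Then
\begin{equation}\label{eq:rec}
Q_h(n)=2\,\EXP{Q_{h-1}(N(\MND))}\qquad(h\ge1,\ n\ge d).
\end{equation}

\begin{lemma}\label{lem:Qconvex}
For each $h$, the function $n\mapsto Q_h(n)$ is convex.
\end{lemma}

\begin{proof}
The increment $Q_h(n+1)-Q_h(n)$ is the probability that ball $n+1$ reaches depth $h$. It is the expected sum of $\Pi_v$ over the nodes $v$ of depth $h$ whose proper ancestors are all full after $n$ balls. This set of nodes grows with $n$.
\end{proof}

The next proposition is essentially the known analysis of median-of-$(2t-1)$ search trees \cite{pm,devroye93,devroye99}. We include a proof that covers both parities of $d$.

\begin{proposition}\label{prop:moment}
Fix $d$ and $c>0$, let $h=\lceil c\log n\rceil$, and let $n\to\infty$.
\begin{enumerate}
\item If $c>1/\mu$, then $Q_h(n)/n\to0$. If $c>\gamma$, then $Q_h(n)\to0$.
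\item If $c<1/\mu$, then $Q_h(n)/n\to1$.
\item If $c<\gamma$, then $\PROB{H(\MND)\ge h}\to1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\lambda>1$ and $\varphi(\lambda)<\rho<1$. By \eqref{eq:binomial} and bounded convergence, there is $n_0\ge d$ such that $2\,\EXP{N(M_{m,d})^\lambda}\le\rho m^\lambda$ for $m\ge n_0$. We claim that
$$
Q_j(m)\le\rho^{\,j-n_0}m^\lambda\qquad\text{for all }j,m\ge0.
$$
For $j\le n_0$ this follows from $Q_j(m)\le m$. For $j>n_0>m$ the left side is zero. The remaining cases follow from \eqref{eq:rec} by induction on $j$. Thus $Q_h(n)=\mathcal O(n^{\lambda+c\log\rho})$. If $c>1/\mu$, the exponent is less than $1$ for $\lambda$ near $1$ and $\rho$ near $\varphi(\lambda)$. If $c>\gamma$, it can be made negative. This proves part 1.

Now take $0<\lambda<1$, so that $\varphi(\lambda)>1$. Jensen's inequality and \eqref{eq:binomial} give $2\,\EXP{N(M_{m,d})^\lambda}\le\varphi(\lambda)m^\lambda$. By induction on $j$, the expected number of balls at depth exactly $j$ is at most $d\,n^\lambda\varphi(\lambda)^j$. Hence $n-Q_h(n)=\mathcal O(n^{\lambda+c\log\varphi(\lambda)})$. If $c<1/\mu$, the exponent is less than $1$ for $\lambda$ near $1$. This proves part 2.

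The positions $\log(1/\Pi_v)$ form a branching random walk with Laplace transform $\varphi$. The Hammersley--Kingman--Biggins theorem \cite{biggins} states that the least position in generation $h$, divided by $h$, tends almost surely to $\sup_{\lambda>0}\lambda^{-1}\log(1/\varphi(\lambda))$, which is $1/\gamma$. So if $c<\gamma$, there is $\delta>0$ such that, with probability tending to one, some node $v$ of depth $h$ has $n\Pi_v\ge n^\delta$. The number of paths through $v$ is conditionally binomial$(n,\Pi_v)$, and so exceeds $dh$ with probability tending to one. At most $dh$ of the corresponding balls stop above $v$. This proves part 3.
\end{proof}

\section{A hemisphere lemma}\label{sec:hemi}

In this section $d\ge0$ and $n\ge d+1$. Let $\ell_0,\ell_1,\dots,\ell_n$ be linear forms on $\RR^{d+1}$, any $d+1$ of which are independent. Their kernels cut the sphere $\Sph^d$ into relatively open cells, which form a regular cell complex. For a cell $F$, let $F_-$, $F_0$ and $F_+$ be the sets of $i\in[n]$ for which $\ell_i$ is negative, zero and positive on $F$. The \emph{level} of $F$ is $|F_-|$, and we always have $|F_0|\le d$. The form $\ell_0$ serves only to define the closed hemisphere $X=\{\ell_0\ge0\}\cap\Sph^d$.

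Give each cell the weight
$$
w_d(F)=\frac{x^{|F_-|}\,(1-y)^{d-|F_0|}\,(1-xy)^{|F_0|}}{(1-x)^{d+1}},
$$
a power series in $x$ and a polynomial of degree $d$ in $y$. Define $G$ and $\beta$ by
$$
G(x,y)=\sum_{F\subseteq X}(-1)^{\dim F}w_d(F)=\sum_{k\ge0}\sum_{b=0}^d\beta(b,k)\,x^ky^b.
$$
This change of variables is a variant of those behind Mulmuley's $h$-matrix \cite{mulmuley,wagner} and the $g$-matrix of Streltsova and Wagner \cite{sw1,sw2}. The second part of the next lemma is a relation of Dehn--Sommerville type, like those found there. We use the convention $\binom mb=m(m-1)\cdots(m-b+1)/b!$ for all integers $m$, and $\binom mb=0$ for $b<0$.

\begin{lemma}\label{lem:identities}
\begin{enumerate}
\item Let $0\le b\le d$, $a=d-b$ and $k'=n-d-1-k$. The coefficient of $x^ky^b$ in $w_d(F)$ is zero if $|F_-|>k$, and otherwise equals
$$
\binom{k+a-|F_-|}{a}\binom{k'+b-|F_+|}{b}.
$$
\item The sum of $(-1)^{\dim F}w_d(F)$ over the cells of the open hemisphere $\{\ell_0>0\}$ is $y^dG(x,1/y)$.
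\end{enumerate}
\end{lemma}

\begin{proof}
Put $u=k-|F_-|$ and $j=|F_0|$. Then $k'+b-|F_+|=b-1-(u+d-j)$. So part 1 says that, for $u\ge0$, the coefficient of $x^uy^b$ in $P_j=(1-y)^{d-j}(1-xy)^j(1-x)^{-d-1}$ is
$$
c_j(u,b)=(-1)^b\binom{u+d-b}{u}\binom{u+d-j}{b}.
$$
This is true for $j=0$. Since $(1-y)P_{j+1}=(1-xy)P_j$, it remains to check that
$$
c_j(u,b)-c_{j+1}(u,b)=c_j(u-1,b-1)-c_{j+1}(u,b-1).
$$
By Pascal's rule, both sides equal $(-1)^b\binom{u+d-b}{u}\binom{u+d-j-1}{b-1}$.

For part 2, the closure of a cell $F$ is a ball, so $\sum_{E\subseteq\overline F}(-1)^{\dim E}=1$. Insert this factor and exchange the sums. The required sum becomes
$$
\sum_{E\subseteq X}(-1)^{\dim E}\sum_F(-1)^{d-|F_0|}w_d(F),
$$
where $F$ ranges over the cells of the open hemisphere whose closure contains $E$. By general position, these cells correspond to the ways of giving each index in $E_0$ one of the signs $0,+,-$. With $j=|E_0|$, the inner sum is therefore
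$$
\frac{x^{|E_-|}(y-1)^{d-j}\big[(1-xy)+(y-1)+x(y-1)\big]^j}{(1-x)^{d+1}}
=\frac{x^{|E_-|}(y-1)^{d-j}(y-x)^j}{(1-x)^{d+1}}.
$$
This is $y^d$ times $w_d(E)$ evaluated at $(x,1/y)$.
\end{proof}

\begin{lemma}[The hemisphere lemma]\label{lem:hemi}
For $0\le b\le d$ and $0\le k\le n-d-1$,
$$
0\le\beta(b,k)\le W_d(b,k).
$$
\end{lemma}

We shall build a chain complex whose homology lies in a single degree and has dimension $W_d(b,k)$. Up to an exact complex, it is the direct sum of a part carried by the cells of low level and a part carried by the cells of high level. The Euler characteristic of the low part is $\pm\beta(b,k)$.

Two devices in the proof have precedents. Convexity is used as in the cellular resolutions of Bayer and Sturmfels \cite{bs} and of Novik, Postnikov and Sturmfels \cite{nps}. Positivity of a truncated Euler characteristic is obtained in the spirit of Eisenbud and Schreyer \cite{es}. Wagner's bounds \cite{wagner} also use multilinear algebra, applied there to a linear ordering of the vertices.

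\begin{proof}
Put $a=d-b$ and $k'=n-d-1-k$, so that
\begin{equation}\label{eq:sum}
(k+a)+(k'+b)=n-1.
\end{equation}

\emph{Koszul complexes.} Let $\nu=n-k-a$, which lies in $[n]$. Let $R_j$ be the space of real homogeneous polynomials of degree $j$ in $\nu$ variables. Choose $f_1,\dots,f_n\in R_1$, any $\nu$ of which are independent. For $I\subseteq[n]$, let $K(I)$ be the part of total degree $a$ of the Koszul complex of $(f_i)_{i\in I}$. Thus, for $0\le p\le a$,
$$
K(I)_p=\bigoplus_{T\subseteq I,\ |T|=p}e_T\otimes R_{a-p},\qquad
\partial(e_T\otimes g)=\sum_{i\in T}\pm\,e_{T\setminus\{i\}}\otimes f_ig,
$$
with the usual alternating signs. We need two facts.
\begin{enumerate}
\item[(K1)] $\sum_p(-1)^{a-p}\dim K(I)_p=\binom{|I|-\nu}{a}$.
\item[(K2)] If $|I|\ge\nu$, the homology of $K(I)$ lies in degree $a$ and has dimension $\binom{|I|-\nu}{a}$.
\end{enumerate}
The first follows by extracting the coefficient of $s^a$ from $(1+s)^{|I|}(1+s)^{-\nu}$. For the second, change basis in the span of the $e_i$ so that the forms become the $\nu$ variables followed by $|I|-\nu$ zeros. The full Koszul complex is then the tensor product of the Koszul resolution of $\RR$ and an exterior algebra on $|I|-\nu$ generators with zero differential.

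Define $K'(I)$ in the same way, with $b$ and $\nu'=n-k'-b$ in place of $a$ and $\nu$. To a cell $F$ attach the complex
$$
K_F=K(F_+\cup F_0)\otimes K'(F_-\cup F_0),
$$
and note that
\begin{equation}\label{eq:excess}
|F_+\cup F_0|-\nu=k+a-|F_-|,\qquad |F_-\cup F_0|-\nu'=k'+b-|F_+|.
\end{equation}
If $E\subseteq\overline F$, then $K_F\subseteq K_E$. So for every subcomplex $Y$ of $X$,
$$
\TT(Y)=\bigoplus_{F\subseteq Y}[F]\otimes K_F
$$
is a subcomplex of $C_*(X)\otimes K([n])\otimes K'([n])$. Here $C_*$ denotes real cellular chains, and $[F]$ is the generator of $F$.

\emph{The homology of $\TT(X)$.} The augmentation $C_*(X)\to\RR$ induces a chain map
$$
\TT(X)\longrightarrow K([n])\otimes K'([n]).
$$
Filter both sides by the Koszul degree. The associated graded map is a direct sum of augmentations $C_*(Y_{T,T'})\to\RR$, where $|T|\le a$, $|T'|\le b$ and
$$
Y_{T,T'}=\{\xi\in X:\ \ell_i(\xi)\ge0\text{ for }i\in T,\ \ \ell_i(\xi)\le0\text{ for }i\in T'\}.
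$$
As $|T\cup T'|\le d$, there is a point $\xi_0\in\Sph^d$ with $\ell_0(\xi_0)>0$ and $\ell_i(\xi_0)=0$ for all $i\in T\cup T'$. The set $Y_{T,T'}$ is cut from the sphere by a convex cone that contains $\xi_0$ but not $-\xi_0$. It therefore contracts to $\xi_0$ along great circles. Each augmentation is thus an isomorphism in homology, and so is our chain map. By (K2) and the K\"unneth formula, the homology of $\TT(X)$ lies in degree $a+b=d$ and has dimension
$$
\binom{k+a}{a}\binom{k'+b}{b}=W_d(b,k).
$$

\emph{The splitting.} Let $L$ consist of the cells of $X$ with $|F_-|\le k$, and $L'$ of those with $|F_+|\le k'$. Both are subcomplexes. They are disjoint, because every cell has $|F_-|+|F_+|\ge n-d=k+k'+1$.

Let $F$ be a cell in neither. By \eqref{eq:sum}, we have $|F_-|\le k+a$ or $|F_+|\le k'+b$. In the first case $0\le k+a-|F_-|<a$, so $K(F_+\cup F_0)$ is exact by (K2) and \eqref{eq:excess}. In the second case $K'(F_-\cup F_0)$ is exact for the same reason. Either way $K_F$ is exact. Filtering by the dimension of the cells, we see that the quotient of $\TT(X)$ by $\TT(L)\oplus\TT(L')$ is exact.

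Consequently the homology of $\TT(L)$ is a direct summand of that of $\TT(X)$. It lies in degree $d$ and has dimension at most $W_d(b,k)$. This dimension is $\sum_p(-1)^{d-p}\dim\TT(L)_p$, which by (K1) and \eqref{eq:excess} equals
$$
\sum_{F\subseteq L}(-1)^{\dim F}\binom{k+a-|F_-|}{a}\binom{k'+b-|F_+|}{b}.
$$
By Lemma \ref{lem:identities}, the last sum is $\beta(b,k)$.
\end{proof}

\section{The convex balance lemma and a proof of Theorem \ref{thm:convex}}\label{sec:balance}

We now pass to the whole sphere. A \emph{spherical arrangement} is a list of $n\ge d+1$ linear forms $\ell_1,\dots,\ell_n$ on $\RR^{d+1}$, any $d+1$ of which are independent. Its vertices are the cells with $|F_0|=d$. Let $v_{\le k}$ be the number of vertices of level at most $k$, and put
$$
\Gamma(x,y)=\sum_F(-1)^{\dim F}w_d(F),
$$
the sum being over all cells that these $n$ forms cut out of $\Sph^d$. At $y=1$ only the vertices contribute, so
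\begin{equation}\label{eq:y1}
\Gamma(x,1)=\sum_{k\ge0}v_{\le k}\,x^k.
\end{equation}

Suppose that the arrangement is the \emph{equator} of an arrangement in $\Sph^{d+1}$, that is, its restriction to $\{\ell_0=0\}$. Let $G$ be the series of the hemisphere $\{\ell_0\ge0\}$ of $\Sph^{d+1}$. The equator is the closed hemisphere minus the open one, and $w_{d+1}(F)=\frac{1-y}{1-x}\,w_d(F)$ on it. Hence Lemma \ref{lem:identities} gives
\begin{equation}\label{eq:equator}
\frac{1-y}{1-x}\,\Gamma(x,y)=G(x,y)-y^{d+1}G(x,1/y).
\end{equation}

\begin{lemma}[The convex balance lemma]\label{lem:balance}
For every spherical arrangement of $n$ forms in $\Sph^d$ with $d\ge1$, and for $0\le k\le n-d-2$,
$$
\sum_{l\le k}v_{\le l}\le\sum_{l\le k}e_{\le l}(\MND).
$$
\end{lemma}

\begin{proof}
Add a coordinate $\eta$, put $\ell_0=\eta$, and replace $\ell_i$ by $\ell_i+c_i\eta$. For generic $c_1,\dots,c_n$, any $d+2$ of these $n+1$ forms are independent, and the given arrangement is their equator. Take the coefficient of $x^k$ in \eqref{eq:equator}, divide by $1-y$, and let $y\to1$. By \eqref{eq:y1}, we obtain
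$$
\sum_{l\le k}v_{\le l}=\sum_{b=0}^{d+1}(d+1-2b)\,\beta(b,k).
$$
Apply Lemma \ref{lem:hemi} in dimension $d+1$, using the upper bound for $b\le d/2$ and the lower bound for $b>d/2$. The result is the right side of \eqref{eq:count2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
We may assume $n\ge d+2$, since otherwise $N(S)$ has the same law for all $S$. Identify $\RR^{d+1}$ with the space of affine functions on $\RR^d$, and let $\ell_i$ be evaluation at the $i$th point of $S$. The vertices of level $k$ of this spherical arrangement are the $k$-facets of $S$. Therefore
$$
\sum_{l\le k}v_{\le l}=\sum_{l\le k}e_{\le l}(S)=2\binom nd\,\EXP{(k+1-N(S))_+}.
$$
So Lemma \ref{lem:balance} proves the theorem for $\psi(m)=(j-m)_+$ with $1\le j\le n-d-1$. Affine functions give equality, because $\EXP{N(S)}=(n-d)/2$ for every $S$. Every convex function on $\{0,\dots,n-d\}$ is an affine function plus a nonnegative combination of these.
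\end{proof}

\section{Dominated trees and proofs of Theorems \ref{thm:constants} and \ref{thm:depth}}\label{sec:trees}

\begin{proof}[Proof of Theorem \ref{thm:depth}]
Let $q_h(S)$ be the expected number of points of $S$ at depth at least $h$. We show that $q_h(S)\le Q_h(n)$ by induction on $h$. This is clear if $h=0$ or $n<d$. Otherwise let $S^-$ and $S^+$ be the two sides of the root split. Each has size distributed as $N(S)$. By the induction hypothesis, then Theorem \ref{thm:convex} with Lemma \ref{lem:Qconvex}, and finally \eqref{eq:rec},
\begin{align*}
q_h(S)=\EXP{q_{h-1}(S^-)+q_{h-1}(S^+)}&\le2\,\EXP{Q_{h-1}(N(S))}\\
&\le2\,\EXP{Q_{h-1}(N(\MND))}=Q_h(n).\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:constants}]
Let $h=\lceil c\log n\rceil$. For every $S\in\SND$ we have
$$
\PROB{H(S)\ge h}\le q_h(S)\le Q_h(n).
$$
Parts 1 and 3 of Proposition \ref{prop:moment} now give $C_H(d)=\gamma\log2$, together with the limit for $H(\MND)$.

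Let $\Phi$ be the fraction of the points that have depth at least $h$. Then
$$
h\,\Phi\le D(S)\le h+\Phi\,H(S).
$$
If $c>1/\mu$, then $\EXP{\Phi}\le Q_h(n)/n\to0$, while $H(S)\le(\gamma+1)\log n$ with probability tending to one. Both statements are uniform in $S$. If $c<1/\mu$ and $S=\MND$, then $\Phi\to1$ in probability by part 2 of Proposition \ref{prop:moment}. This gives $C_D(d)=(\log2)/\mu$, together with the limit for $D(\MND)$.

The expansion of $C_D(d)$ follows from $\mu=\log2-1/(4t)+\mathcal O(t^{-2})$. For the height, write
$$
\frac1\gamma=\sup_{\lambda>1}\Big(\sigma(\lambda)-\frac{\log2}{\lambda}\Big),\qquad
\sigma(\lambda)=\frac1\lambda\sum_{i=t}^{2t-1}\log\Big(1+\frac\lambda i\Big).
$$
Uniformly for $\lambda\le4\sqrt t$, we have $\sigma(\lambda)=\log2-\lambda/(4t)+\mathcal O(1/t)$. Taking $\lambda=2\sqrt{t\log2}$, we see that the supremum over this range is $\log2-\sqrt{(\log2)/t}+\mathcal O(1/t)$. Since $\sigma$ is decreasing, larger values of $\lambda$ give at most $\log2-1/\sqrt t+\mathcal O(1/t)$, which is smaller for large $t$. Hence $\gamma\log2=1+(t\log2)^{-1/2}+\mathcal O(1/t)$, as claimed.
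\end{proof}

\section{Sharper bounds on $({\le}k)$-facets and a proof of Theorem \ref{thm:affine}}\label{sec:facets}

The lower bound in the hemisphere lemma has one more consequence.

\begin{lemma}\label{lem:positive}
For a spherical arrangement of $n$ forms in $\Sph^d$ with $d\ge0$, the coefficient of $x^ky^b$ in $\Gamma$ is nonnegative whenever $k\le n-d-1$.
\end{lemma}

\begin{proof}
Choose a generic form $\ell_0$. Its kernel either misses a cell or cuts it into two cells of the same dimension and one of the next lower dimension. So subdividing by $\ell_0$ does not change $\Gamma$. Split the sphere into the closed hemisphere $\{\ell_0\ge0\}$ and the open hemisphere $\{\ell_0<0\}$. By Lemma \ref{lem:identities}, the coefficient is $\beta^+(b,k)+\beta^-(d-b,k)$, where $\beta^\pm$ belong to the two closed hemispheres. Both terms are nonnegative by Lemma \ref{lem:hemi}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:affine}]
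By central projection, a simple arrangement of halfspaces in $\RR^d$ is the part $\{\ell_0>0\}$ of an arrangement as in Section \ref{sec:hemi}. Setting $y=1$ in $G$ shows that it has exactly $\sum_{b=0}^d\beta(b,k)$ vertices of level at most $k$.

Let $\Gamma'$ be the series of its equator, a spherical arrangement in $\Sph^{d-1}$, and let $J=\lfloor(d-1)/2\rfloor$. Apply \eqref{eq:equator} with $d-1$ in place of $d$, divide by $1-y$, and take the coefficient of $x^ky^J$. By Lemma \ref{lem:positive},
$$
\sum_{b\le J}\big(\beta(b,k)-\beta(d-b,k)\big)=\sum_{l\le k}[x^ly^J]\,\Gamma'\ge0.
$$
So we may replace the terms with $b>d/2$ by their mirror images. By Lemma \ref{lem:hemi} and \eqref{eq:count1},
$$
\sum_{b=0}^d\beta(b,k)\le\sum_{b=0}^d\beta\big(\min(b,d-b),k\big)\le e_{\le k}(\MND).
$$
This proves part 1.

Now let $S\in\SND$, and let $o\in\RR^d$ lie on no hyperplane spanned by $S$. Use the arrangement from the proof of Theorem \ref{thm:convex}, and let $\ell_0$ be evaluation at $o$, or its negative. By part 1, at most $e_{\le k}(\MND)$ of the $({\le}k)$-facets of $S$ have $o$ on their positive side, and the same holds for the negative side. This gives the factor $2$.

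Each $({\le}k)$-facet has at least $n-d-k$ points of $S$ on its open positive side. Take $o$ very close to each point of $S$ in turn, and add the $n$ inequalities. We get $(n-d-k)\,e_{\le k}(S)\le n\,e_{\le k}(\MND)$, which completes part 2.

Finally, suppose that $(d+1)(k+d)<n$. The open positive side of a $({\le}k)$-facet misses at most $k+d$ points of $S$, so any $d+1$ of these halfspaces have a common point. By Helly's theorem they all do. Their intersection is open, so we may choose $o$ in it. This proves part 3.
\end{proof}

For $d\ge4$ and $n/(d+1)-d\le k<(n-d)/2$, conjecture \eqref{eq:conj} remains open in general. In that range we have it after summation over $k$, and term by term within a factor of $2$. Closing the gap is likely to need a further ingredient, since Welzl \cite{welzl} showed that the case $d=3$ is already equivalent to the Generalized Lower Bound Theorem for simplicial $m$-polytopes with at most $m+4$ vertices.

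\begin{thebibliography}{99}

\bibitem{alon}
N.~Alon and E.~Gy\H{o}ri.
The number of small semispaces of a finite set of points in the plane.
{\em Journal of Combinatorial Theory, Series A}, 41:154--157, 1986.

\bibitem{bs}
D.~Bayer and B.~Sturmfels.
Cellular resolutions of monomial modules.
{\em Journal f\"ur die reine und angewandte Mathematik}, 502:123--140, 1998.

\bibitem{biggins}
J.~D. Biggins.
The first- and last-birth problems for a multitype age-dependent branching process.
{\em Advances in Applied Probability}, 8:446--459, 1976.

\bibitem{cs}
K.~L. Clarkson and P.~W. Shor.
Applications of random sampling in computational geometry, II.
{\em Discrete and Computational Geometry}, 4:387--421, 1989.

\bibitem{devroye93}
L.~Devroye.
On the expected height of fringe-balanced trees.
{\em Acta Informatica}, 30:459--466, 1993.

\bibitem{devroye99}
L.~Devroye.
Universal limit laws for depths in random trees.
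{\em SIAM Journal on Computing}, 28:409--432, 1999.

\bibitem{dk}
L.~Devroye and J.~King.
Random hyperplane search trees in high dimensions.
arXiv:1106.0461, 2011.

\bibitem{dkm}
L.~Devroye, J.~King, and C.~McDiarmid.
Random hyperplane search trees.
{\em SIAM Journal on Computing}, 38:2411--2425, 2009.

\bibitem{eckhoff}
J.~Eckhoff.
Helly, Radon, and Carath\'eodory type theorems.
In {\em Handbook of Convex Geometry}, pages 389--448, 1993.

\bibitem{es}
D.~Eisenbud and F.-O. Schreyer.
Betti numbers of graded modules and cohomology of vector bundles.
{\em Journal of the American Mathematical Society}, 22:859--888, 2009.

\bibitem{hns}
A.~Hubard, C.~S. Ndiaye, and O.~Sol\'e-Pi.
Crossing numbers of simplicial complexes.
arXiv:2610.21017, 2026.

\bibitem{linhart}
J.~Linhart.
The Upper Bound Conjecture for arrangements of halfspaces.
{\em Beitr\"age zur Algebra und Geometrie}, 35:29--35, 1994.

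\bibitem{mcmullen}
P.~McMullen.
The maximum numbers of faces of a convex polytope.
{\em Mathematika}, 17:179--184, 1970.

\bibitem{mulmuley}
K.~Mulmuley.
Dehn--Sommerville relations, upper bound theorem, and levels in arrangements.
In {\em Proceedings of the 9th Annual Symposium on Computational Geometry}, pages 240--246, 1993.

\bibitem{nps}
I.~Novik, A.~Postnikov, and B.~Sturmfels.
Syzygies of oriented matroids.
{\em Duke Mathematical Journal}, 111:287--317, 2002.

\bibitem{peck}
G.~W. Peck.
On $k$-sets in the plane.
{\em Discrete Mathematics}, 56:73--74, 1985.

\bibitem{pm}
P.~V. Poblete and J.~I. Munro.
The analysis of a fringe heuristic for binary search trees.
{\em Journal of Algorithms}, 6:336--350, 1985.

\bibitem{sw2}
E.~Streltsova and U.~Wagner.
Linear relations between face numbers of levels in arrangements.
arXiv:2504.07752, 2025.

\bibitem{sw1}
E.~Streltsova and U.~Wagner.
Sublevels in arrangements and the spherical arc crossing number of complete graphs.
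arXiv:2504.07770, 2025.

\bibitem{wagner}
U.~Wagner.
On a geometric generalization of the Upper Bound Theorem.
In {\em Proceedings of the 47th Annual IEEE Symposium on Foundations of Computer Science}, pages 635--645, 2006.

\bibitem{welzl}
E.~Welzl.
Entering and leaving $j$-facets.
{\em Discrete and Computational Geometry}, 25:351--364, 2001.

\end{thebibliography}

\end{document}
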